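\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Diag}{Diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ploc}{\phi_{local}}
\newcommand{\popt}{\phi_{sparsest}}
\newcommand{\psdp}{\phi_{SDP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{{\sc Sparsest cut} under a weaker local expansion condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a $(1+\eps)$-approximation for {\sc sparsest cut} in time $2^{O(r)}\poly(n)$ on graphs where sets of size at most $n/r$ expand more than the sparsest cut by a factor of order
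\[
\eps^{-1}\min\Big\{\sqrt{\log(n/r)\log r},\ \log^{3/4}(n/r)\Big\}.
\]
Arora, Ge and Sinop required a factor $\eps^{-2}\sqrt{\log n\log r}$, which grows to $\log n$ for large $r$. If time $2^{O(rn^{\gamma})}$ is allowed, then $\eps^{-1}\sqrt{(\log n)/\gamma}$ suffices. We give one algorithm based on the Lasserre hierarchy and another based on flows. Both rest on a new rounding procedure, which runs a heat kernel on a graph whose capacities have been divided by edge lengths.

The same procedure gives a polynomial-time bicriteria $O(\log^{3/4}n)$-approximation for {\sc small-set expansion}. To our knowledge this is the first $o(\log n)$ ratio that holds for every set size.
\end{abstract}

\section{Introduction}

This paper concerns the graphs on which (uniform) {\sc sparsest cut} can be solved almost exactly. On general graphs the best known ratio is still the $O(\sqrt{\log n})$ of Arora, Rao and Vazirani~\cite{ARV}. Recent preprints show that their relaxation has integrality gap $\sqrt{\log n}$ up to powers of $\log\log n$~\cite{OAIgap}, and that every constant ratio is NP-hard~\cite{OAIhard}. A $(1+\eps)$-approximation therefore needs an assumption on the input.

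Arora, Ge and Sinop~\cite{AGS} found a natural one. Let $\ploc$ be the least sparsity of a set of at most $n/r$ vertices, and let $\popt$ be the least sparsity of any set. They showed that $O(r)$ rounds of the Lasserre hierarchy give a $(1+\eps)$-approximation once
\[
\ploc/\popt\gg \eps^{-2}\sqrt{\log n\log r}.
\]
The factor $\sqrt{\log n}$ is to be expected, since their algorithm recovers the ARV bound on all graphs. The factor $\sqrt{\log r}$ is less welcome. It means that spending more time raises the required gap, and for $r=n^{\Omega(1)}$ the gap is $\log n$.

Their method cannot avoid this. It proves that the SDP vectors are mostly covered by $r$ small balls. On the hypercube $\{\pm1\}^h$ we have $\ploc/\popt=\Theta(\log r)$, and the optimal vectors $u/\sqrt h$ can only be covered by $n^{\Omega(1)}$ small balls. So for $r=n^{c}$, with $c$ a small constant, a ball covering needs a gap of $\Omega(\log n)$. However, the rounding algorithm only needs the vectors to lie near a low-dimensional \emph{subspace}, and this is what we establish directly.

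We show (Theorem~\ref{thm:main} and Corollary~\ref{cor:alg}) that $\ploc/\popt\gg K/\eps$ suffices for a $(1+\eps)$-approximation in time $2^{O(k)}\poly(n)$, for either of the following choices of $k$ and $K$:
\begin{align}
k&=8r, & K&=\min\Big\{\sqrt{\log(n/r)\log r},\ \log^{3/4}(n/r)\Big\};\tag{A}\\
k&=32Tr, & K&=\log(n/r)\big/\sqrt{\log T}\qquad(\text{any integer }T\ge2).\tag{B}
\end{align}
Choice (A) has the running time of \cite{AGS}, and its gap never exceeds $\log^{3/4}n$. It improves the dependence on $n$ and $r$ whenever $\log r\gg\sqrt{\log n}$. For smaller $r$ the gain is only from $\eps^{-2}$ to $\eps^{-1}$. Choice (B) with $T=n^\gamma$ gives $K=O(\sqrt{(\log n)/\gamma})$, so the factor $\sqrt{\log r}$ disappears altogether.

When the condition fails, the algorithm returns a small set of sparsity $O(K/\eps)\popt$. Any algorithm with this property is an $O(K)$-approximation on all graphs. Lowering $K$ further in the case $T=n^\gamma$ would thus mean beating ARV in subexponential time, which is open.

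\paragraph{Comparison with existing work.}
We know of no earlier improvement to the condition of \cite{AGS}. Guruswami and Sinop~\cite{GS13} need the spectral condition $\lambda_r\gg\popt/\eps$. Oveis Gharan and Trevisan~\cite{GT} obtain ratios $O(\sqrt{\log r})$ and $O(1)$ from weaker relaxations. Their assumption concerns $r$ disjoint sets, but its gap is again at least $\sqrt{\log n\log r}$. The algorithm of d'Orsi et al.~\cite{dJRVZ} applies when a sparsest cut is close to the low eigenspace of the graph. Manurangsi and Trevisan~\cite{MT} obtain ratio $O(\sqrt{\log(n/r)})$ on all graphs in time $2^{O(r)}\poly(n)$.

Our rounding has three steps, each with a known ancestor.
\begin{enumerate}\itemsep0pt
\item We approximate the SDP vectors by a Lipschitz map into Euclidean space. This is a form of the ARV structure theorem~\cite{ARV,Lee}, with the dependence on ball sizes used in \cite{MT}. Our short proof adapts the scheme of the Johnson--Lindenstrauss extension theorem~\cite{JL}.
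\item We cut the graph into moderately small pieces, using the trace argument of Arora, Barak and Steurer~\cite{ABS} in continuous time (see also \cite{OW}). On its own that argument suffers the square-root loss of Cheeger's inequality. The main new idea is to run it with each capacity divided by the length of the edge, which makes the cost linear in the lengths.
\item We split the pieces further by Gaussian rounding, as in \cite{CMM,LGT,LRTV}.
\end{enumerate}
If the pieces after step 2 are $T$ times too large, then steps 2 and 3 lose about $\sqrt{\log n/\log T}$ and $\sqrt{\log T}$. These two losses add, and they balance at $\log^{1/4}n$. Step 1 loses a further factor $\sqrt{\log n}$.

\paragraph{Combinatorial algorithm.}
The paper \cite{AGS} also introduced \emph{small-set expander flows}. It routes in the graph a demand graph whose $O(r)$-th eigenvalue is $\Omega(\ploc/(\sqrt{\log n}\,\log^{4.5}r))$. Section~\ref{sec:flows} improves this to $\Omega(\ploc/K)$, without the degree condition that they impose. This gives a second algorithm, which uses no SDP hierarchy.

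\paragraph{Applications to small-set expansion.}
Here the task is to find the least expanding set of size at most $s$, and the output may be larger by a constant factor. The known ratios are $O(\log n)$~\cite{Racke}, $O(\log s)$~\cite{HC}, $O(\sqrt{\log n\log(n/s)})$~\cite{BFK}, and the logarithm of the optimal cut size~\cite{ALLS}. For $s=\sqrt n$ all of these are of order $\log n$ in the worst case. In Section~\ref{sec:sse} we obtain $O(\log^{3/4}s)$ in polynomial time.

\section{Preliminaries and Background}

\subsection{Expansion and Graph Laplacian}

Let $G=(V,E)$ be a connected graph on $n$ vertices with capacities $c_{uv}\ge0$, where $c_{uv}=0$ for non-edges. It need not be regular. A sum over $uv$ ranges over unordered pairs of distinct vertices. For $S\subseteq W\subseteq V$, let $\partial_W(S)$ be the capacity between $S$ and $W\setminus S$, and write $\partial=\partial_V$. The \emph{expansion} and \emph{sparsity} of a nonempty set are
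\[
\Phi(S)=\frac{\partial(S)}{|S|},\qquad \phi(S)=\frac{n\,\partial(S)}{|S|(n-|S|)}.
\]
If $|S|\le n/2$ then $\Phi(S)\le\phi(S)\le2\Phi(S)$. The \emph{cost} of a partition of $W$ is the total capacity of the pairs in $W$ that it separates.

Throughout, $r\ge2$ is an integer and $(k,K)$ is given by (A) or (B). We assume $k\le n$, since otherwise exhaustive search takes time $2^{O(k)}$.

The Laplacian of a graph $F$ with weights $F_{uv}$ is defined by $f^TL_Ff=\sum_{uv}F_{uv}(f_u-f_v)^2$. Its eigenvalues are $\lambda_1(F)\le\lambda_2(F)\le\cdots$. We identify a family of vectors $[X_u]_{u\in V}$ with the matrix $X$ that has them as columns. A semimetric $d$ \emph{dominates} $X$ if $d(u,v)\ge\|X_u-X_v\|^2$ for all $u,v$. We write $X\in\ell_2^2$ if $\|X_u-X_v\|^2$ is itself a semimetric.

Our algorithms are randomized and succeed with high probability. As usual, we ignore the exponentially small errors made in solving convex programs and computing spectra.

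\subsection{Lasserre Relaxation and GS Rounding}

Centering the vertex vectors of the Lasserre relaxation of {\sc sparsest cut} gives $X\in\ell_2^2$ with
\begin{equation}\label{eq:sdp}
\psdp:=\frac{\sum_{uv}c_{uv}\|X_u-X_v\|^2}{\|X\|_F^2}\le\popt .
\end{equation}
Let $X_S^\perp$ be the projection onto the orthogonal complement of the span of $\{X_u:u\in S\}$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the eigenvalues of $XX^T$, padded with zeros. We use two results of Guruswami and Sinop. The first is quoted in the form of \cite[Theorem 2.1]{AGS}.

\begin{theorem}[\cite{GS13,GSfast}]\label{thm:GS}
Let $X$ come from $m+3$ rounds of the relaxation. If some set $S$ of at most $m$ vertices has $\|X_S^\perp X\|_F^2\le\gamma\|X\|_F^2$ with $\gamma<1$, then GS rounding finds a cut of sparsity at most $\psdp/(1-\gamma)$. Solving and rounding together take time $2^{O(m)}\poly(n)$.
\end{theorem}

\begin{theorem}[\cite{GScol}]\label{thm:col}
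For every matrix $X$ and integers $m\ge k\ge1$, some set $S$ of at most $m$ columns satisfies $\|X_S^\perp X\|_F^2\le\frac{m+1}{m+1-k}\sum_{i>k}\sigma_i$.
\end{theorem}

\section{Proof via heat kernels}\label{sec:main}

In view of Theorem~\ref{thm:GS}, our goal is to show that a few of the vectors nearly span all the others.

\begin{theorem}[Main]\label{thm:main}
There is a universal constant $C$ with the following property. Let $(k,K)$ be given by (A) or (B), let $0<\eps<1$, and let $X\in\ell_2^2$ have value $\psdp$ as in \eqref{eq:sdp}. If every set of at most $n/r$ vertices has sparsity at least $CK\psdp/\eps$, then some set $S$ of at most $2k$ vertices satisfies
$\|X_S^\perp X\|_F^2\le\eps\|X\|_F^2$.
\end{theorem}

We will show that vectors that are far from every low-dimensional subspace can be rounded to a small nonexpanding set. The following notion of being high-dimensional is convenient.

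\begin{definition}[Spread vectors]
For $X_u\ne0$ write $x_u=X_u/\|X_u\|$. A nonzero family $X$ is \emph{$s$-spread} if, for some $0\le\tau\le\|X\|_F^2/4n$,
\[
\sum_{u:\ \|X_u\|^2>\tau}x_ux_u^T\preceq sI .
\]
\end{definition}

\begin{theorem}[Rounding]\label{thm:round}
Let $2\le s<n$, let $X$ be $s$-spread, let $d$ dominate $X$, and put $\psi=\sum_{uv}c_{uv}d(u,v)/\|X\|_F^2$. Each of the following can be found in polynomial time.
\begin{enumerate}
\item[(a)] For any fixed $0<\delta\le1$, a set $S$ with $|S|\le(1+\delta)s$ and
\[
\Phi(S)\le O_\delta\Big(\min\Big\{\sqrt{\log s\,\log(2n/s)},\ \log^{3/4}s\Big\}\Big)\,\psi .
\]
\item[(b)] For any $T\ge2$, a set $S$ with $|S|\le8Ts$ and
$\Phi(S)\le O\big(\sqrt{\log s}\,\sqrt{1+\log s/\log T}\big)\,\psi$.
\end{enumerate}
\end{theorem}

Let us first see why this implies the main theorem.

\begin{corollary}\label{cor:flat}
Suppose $X\neq0$, $XX^T\preceq(\|X\|_F^2/k)I$, and $d$ dominates $X$. Then in polynomial time we can find a set of size at most $n/r$ and sparsity $O(K)\sum_{uv}c_{uv}d(u,v)/\|X\|_F^2$.
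\end{corollary}

\begin{proof}
Take $\tau=\|X\|_F^2/4n$. Then $\sum_{\|X_u\|^2>\tau}x_ux_u^T\preceq XX^T/\tau\preceq(4n/k)I$, so $X$ is $s$-spread for $s=4n/k$, and $4\le s<n$. In case (A) we have $2s=n/r$, and we apply part (a) with $\delta=1$. In case (B) we have $8Ts=n/r$, and we apply part (b), noting that $s,T\le n/r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\sigma_k=0$ then fewer than $k$ columns span $X$, so assume $\sigma_k>0$. Let $M$ be the linear map that scales the $i$-th eigenvector of $XX^T$ by $\sqrt{\sigma_k/\sigma_i}$ for $i\le k$, and fixes the others. Put $X'=MX$. The largest eigenvalue of $X'X'^T$ is $\sigma_k$, and
\[
\|X'\|_F^2=k\sigma_k+\sum_{i>k}\sigma_i .
\]
Since $M$ is a contraction, $d(u,v)=\|X_u-X_v\|^2$ dominates $X'$. Corollary~\ref{cor:flat} applied to $X'$ gives a set $R$ with $|R|\le n/r$ and
\begin{equation}\label{eq:tail}
\phi(R)\cdot\sum_{i>k}\sigma_i\le O(K)\,\psdp\|X\|_F^2 .
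\end{equation}
By hypothesis $\phi(R)\ge CK\psdp/\eps$. For $C$ large enough this gives $\sum_{i>k}\sigma_i\le\frac\eps2\|X\|_F^2$. Now apply Theorem~\ref{thm:col} with $m=2k$.
\end{proof}

The rest of the section proves Theorem~\ref{thm:round}.

\subsection{Reducing to unit vectors}

\begin{lemma}\label{lem:unit}
In the setting of Theorem~\ref{thm:round} we have $\psi>0$, and we can find a nonempty $U\subseteq V$ and a metric $\rho$ on $U$ such that
\[
\sum_{u\in U}x_ux_u^T\preceq sI,\qquad \|x_u-x_v\|^2\le\rho(u,v),\qquad
\partial(U)+\sum_{uv\subseteq U}c_{uv}\rho(u,v)\le104\,\psi|U| .
\]
\end{lemma}

\begin{proof}
Scale so that $\|X\|_F^2=1$. If $\psi=0$, then all $X_u$ are equal because $G$ is connected, and this forces $s\ge n$. So $\psi>0$. After adding a small constant to all distances, we may assume that $d(u,v)>0$ for $u\ne v$ and that $\sum_{uv}c_{uv}d(u,v)\le2\psi$. Define
\[
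a_u=\min_{v\in V}\big(\|X_v\|^2+d(u,v)\big).
\]
Then $|a_u-a_v|\le d(u,v)$. Also $a_u\le\|X_u\|^2\le2a_u$, because $\|X_u\|^2\le2\|X_v\|^2+2d(u,v)$ for every $v$.

Let $\rho$ be the shortest-path metric of the complete graph on $\{u:a_u>\tau\}$ in which $uv$ has length $12\,d(u,v)/\min(a_u,a_v)$. Consider a path $u=u_0,\dots,u_m=v$ whose edges have lengths $12\xi_1,\dots,12\xi_m$, and let $\xi=\sum_i\xi_i$. We have $d(u_{i-1},u_i)\le\xi_ia_{u_{i-1}}$, and hence $a_{u_i}\le(1+\xi_i)a_{u_{i-1}}$. Thus every $a_{u_i}$ is at most $e^\xi a_u$, and $d(u,v)\le\xi e^\xi a_u$. Since $\|x_u-x_v\|\le2\|X_u-X_v\|/\|X_u\|$, we get
\[
\|x_u-x_v\|^2\le\min\{4,\ 4\xi e^\xi\}\le12\xi .
\]
Therefore $\|x_u-x_v\|^2\le\rho(u,v)$.

For $z\ge\tau$ let $U_z=\{u:a_u>z\}$. Each $U_z$ satisfies the first condition, because $X$ is $s$-spread. Moreover
\[
\int_\tau^\infty|U_z|\,dz\ge\sum_ua_u-n\tau\ge\frac14,
\qquad
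\int_\tau^\infty\partial(U_z)\,dz\le\sum_{uv}c_{uv}|a_u-a_v|\le2\psi,
\]
\[
\int_\tau^\infty\sum_{uv\subseteq U_z}c_{uv}\rho(u,v)\,dz\le\sum_{uv\subseteq U_\tau}c_{uv}\rho(u,v)\min(a_u,a_v)\le24\psi .
\]
So one of the at most $n$ nonempty sets $U_z$ satisfies the last condition.
\end{proof}

\subsection{Lipschitz approximation}

The metric $\rho$ bounds \emph{squared} distances between the $x_u$. We now move the vectors slightly so that it bounds the distances themselves.

\begin{lemma}\label{lem:lip}
Let $U$ and $\rho$ be as in Lemma~\ref{lem:unit}, and let $0<\eta\le1/4$. Put $b=\sqrt{2\ln(32s/\eta)}$ and $\kappa=2b/\eta$. We can find vectors $[y_u]_{u\in U}$ with
\[
\|y_u-x_u\|\le\eta,\qquad\|y_u-y_v\|\le\kappa\,\rho(u,v).
\]
\end{lemma}

\begin{proof}
The constraints are convex in $y$, so it is enough to prove existence. Let $[z]_b$ be the point of $[-b,b]$ nearest to $z$. For a standard Gaussian vector $g$, define
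\[
h_u(g)=\max_{v\in U}\Big([\ip{g}{x_v}]_b-\kappa\rho(u,v)\Big),\qquad y_u=\E\,[g\,h_u(g)].
\]
The triangle inequality gives $|h_u(g)-h_v(g)|\le\kappa\rho(u,v)$ for every $g$. So for any unit vector $e$,
\[
\ip{e}{y_u-y_v}\le\kappa\rho(u,v)\,\E|\ip eg|\le\kappa\rho(u,v),
\]
which proves the second inequality.

For the first, fix $u$. The function $h_u$ is $1$-Lipschitz in $g$, so Gaussian integration by parts gives $y_u=\E\,\nabla h_u(g)$. Let $B=\{v\in U:\rho(u,v)\le1\}$. Every $v\in B$ has $\ip{x_u}{x_v}\ge1/2$, and $\sum_{v\in U}\ip{x_u}{x_v}^2\le s$. Hence $|B|\le4s$. The maximum defining $h_u$ is attained in $B$, because a vertex outside $B$ scores less than $b-\kappa\le-b$, while $u$ scores at least $-b$.

Call $g$ \emph{good} if, for all $v\in B$,
\[
|\ip g{x_v}|<b\qquad\text{and}\qquad\ip g{x_v-x_u}\le b\,\|x_v-x_u\| .
\]
This fails with probability at most $2|B|e^{-b^2/2}\le\eta/4$. For almost every good $g$ we have $\nabla h_u(g)=x_v$, where $v\in B$ attains the maximum. Since $v$ scores at least as much as $u$,
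\[
\kappa\|x_v-x_u\|^2\le\kappa\rho(u,v)\le\ip g{x_v-x_u}\le b\,\|x_v-x_u\| .
\]
So $\|\nabla h_u(g)-x_u\|\le b/\kappa=\eta/2$. For almost every other $g$ this distance is at most $2$. Altogether $\|y_u-x_u\|\le\eta/2+2\cdot\eta/4=\eta$.
\end{proof}

\subsection{Cutting into moderately small pieces}

The next two lemmas use only the following data. We have unit vectors $x_u$ and vectors $y_u$ for $u\in U$, lengths $\ell_{uv}>0$, and numbers $A>0$ and $0<\eta\le1/4$, such that
\begin{equation}\label{eq:H}
\sum_{u\in U}x_ux_u^T\preceq sI,\qquad\|y_u-x_u\|\le\eta,\qquad\|y_u-y_v\|\le\ell_{uv},\qquad\sum_{uv\subseteq U}c_{uv}\ell_{uv}\le A .
\end{equation}

\begin{lemma}\label{lem:heat}
Assume \eqref{eq:H}. Let $T\ge2$ and $\Lambda=\ln(2sT)/\ln T$. We can find a partition of $U$ of cost at most $34\sqrt\Lambda\,A$ in which at least $|U|/2$ vertices lie in parts of size at most $8Ts$.
\end{lemma}

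\begin{proof}
Put $\mu=32A/|U|$ and $p_u=\sum_{v\in U\setminus\{u\}}c_{uv}\ell_{uv}$.

\medskip\noindent{\sc Claim:} \emph{In any $W\subseteq U$ with $|W|>|U|/2$ we can find a nonempty set $S$ with $|S|\le8Ts$ and $\partial_W(S)\le\sqrt\Lambda\sum_{u\in S}(\mu+p_u)$.}
\medskip

Given the claim, start with $W=U$ and keep removing such sets from $W$ until $|W|\le|U|/2$. The removed sets and the final $W$ partition $U$. The cost is at most $\sqrt\Lambda\,(\mu|U|+\sum_up_u)\le34\sqrt\Lambda\,A$, as required.

To prove the claim, let $N=|W|$, and let $L$ be the Laplacian on $W$ with weights $c_{uv}/\ell_{uv}$.

\medskip\noindent\emph{Step 1: $L$ has many small eigenvalues.}
Let $\bar X$ and $Y$ have columns $x_u$ and $y_u$ for $u\in W$. Let $P$ project onto the eigenvectors of $L$ with eigenvalue at most $\mu$. We have
\[
\mu\,\|Y(I-P)\|_F^2\le\tr(YLY^T)=\sum_{uv\subseteq W}\frac{c_{uv}}{\ell_{uv}}\|y_u-y_v\|^2\le A ,
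\]
so $\|Y(I-P)\|_F^2\le|U|/32\le N/16$. Also $\|\bar X-Y\|_F^2\le N/16$. Hence $\|\bar X(I-P)\|_F\le\sqrt N/2$, and so $\|\bar XP\|_F^2\ge3N/4$. On the other hand $\|\bar XP\|_F^2\le s\cdot\rank P$. Thus $\rank P\ge N/2s$.

\medskip\noindent\emph{Step 2: a function with small support and low energy.}
Let $t=(\ln T)/\mu$ and $Z=\tr e^{-tL}$. By Step 1, $Z\ge N/(2sT)$. If $\lambda_i$ are the eigenvalues of $L$, then $\pi_i=e^{-t\lambda_i}/Z$ is a probability distribution on $N$ points, and its entropy is at most $\ln N$. Therefore
\[
t\sum_i\pi_i\lambda_i=\sum_i\pi_i\ln\frac1{\pi_i}-\ln Z\le\ln\frac NZ\le\ln(2sT).
\]
In other words, $\tr(Le^{-tL})\le\mu\Lambda Z$.

Let $q_w$, for $w\in W$, be the columns of the heat kernel $e^{-tL/2}$. Each is a probability vector, and
\[
\sum_w\|q_w\|^2=Z,\qquad\sum_wq_w^TLq_w=\tr(Le^{-tL})\le\mu\Lambda Z .
\]
Put $\theta=1/(8Ts)$ and $f_w=\max(q_w-\theta,0)$, coordinatewise. Then $f_w$ has at most $8Ts$ nonzero entries, and $f_w^TLf_w\le q_w^TLq_w$. Since $f_w^2\ge q_w^2-2\theta q_w$ in each coordinate,
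\[
\sum_w\|f_w\|^2\ge Z-2\theta N\ge Z/2 .
\]
So one of these functions, call it $f$, is nonzero and satisfies $f^TLf\le2\mu\Lambda\|f\|^2$.

\medskip\noindent\emph{Step 3: thresholding in the original graph.}
By the AM--GM inequality,
\[
|f(u)^2-f(v)^2|\le\frac{(f(u)-f(v))^2}{2\sqrt\Lambda\,\ell_{uv}}+\sqrt\Lambda\,\ell_{uv}\big(f(u)^2+f(v)^2\big).
\]
Multiplying by $c_{uv}$ and summing, we get
\[
\sum_{uv\subseteq W}c_{uv}|f(u)^2-f(v)^2|\le\frac{f^TLf}{2\sqrt\Lambda}+\sqrt\Lambda\sum_{u\in W}p_uf(u)^2\le\sqrt\Lambda\sum_{u\in W}(\mu+p_u)f(u)^2 .
\]
Let $S_z=\{u:f(u)^2>z\}$. The left side equals $\int_0^\infty\partial_W(S_z)\,dz$, and the right side equals $\int_0^\infty\sqrt\Lambda\sum_{u\in S_z}(\mu+p_u)\,dz$. So some nonempty $S_z$ satisfies the claim.
\end{proof}

\subsection{Splitting the pieces}

The remaining step uses the correlated sampling technique of Kleinberg and Tardos~\cite{KT}. Its cost depends only on the factor by which the pieces are too large.

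\begin{lemma}\label{lem:gauss}
Assume \eqref{eq:H} with $\eta=\sqrt\delta/6$, where $0<\delta\le1$. Suppose we have a partition of $U$ in which at least $|U|/2$ vertices lie in parts of size at most $m$, where $m\ge s$. Let $\beta=\eta^{-1}\sqrt{8\ln(4m/\delta s)}$. We can refine the partition, at additional cost at most $14\beta A$, so that at least $|U|/8$ vertices lie in parts of size at most $(1+\delta)s$.
\end{lemma}

\begin{proof}
Let $R_u$ be the region under the graph of the density of $\mathcal N(\beta y_u,I)$. It has volume $1$. Draw independent uniform points from $\bigcup_uR_u$, which can be done by rejection sampling. Label each $u$ by the first point that falls in $R_u$, and split each part according to the labels.

Two vertices $u,v$ get the same label exactly when the first point in $R_u\cup R_v$ lies in $R_u\cap R_v$. This has probability $(1-\Delta)/(1+\Delta)$, where $\Delta$ is the total variation distance between the two Gaussians. Since $\Delta=\Pr[\,|\mathcal N(0,1)|\le\beta\|y_u-y_v\|/2\,]$, we have
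\[
\Pr[\text{different labels}]\le2\Delta\le\beta\|y_u-y_v\|,\qquad
\Pr[\text{same label}]\le1-\Delta\le e^{-\beta^2\|y_u-y_v\|^2/8}.
\]
In particular, the expected additional cost is at most $\beta A$.

Fix $u$ in an old part of size at most $m$. Call $v$ \emph{near} if $\|x_u-x_v\|\le3\eta$, and \emph{far} otherwise. A near vertex has $\ip{x_u}{x_v}^2\ge1-\delta/4$. So there are at most $s/(1-\delta/4)\le(1+\delta/2)s$ near vertices, counting $u$ itself. A far vertex has $\|y_u-y_v\|\ge\eta$, so it gets the label of $u$ with probability at most $\delta s/4m$. The new part of $u$ thus contains at most $\delta s/4$ far vertices in expectation. By Markov's inequality, with probability at least $1/2$ this part has size at most $(1+\delta)s$.

The number of vertices in parts of size at most $(1+\delta)s$ therefore has mean at least $|U|/4$. It never exceeds $|U|$, so it is at least $|U|/8$ with probability at least $1/7$. The additional cost exceeds $14\beta A$ with probability at most $1/14$. Each attempt thus succeeds with probability at least $1/14$, and we repeat until one does.
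\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Apply Lemmas~\ref{lem:unit} and~\ref{lem:lip}, with $\eta=\sqrt\delta/6$ for part (a) and $\eta=1/4$ for part (b). Then \eqref{eq:H} holds with $\ell_{uv}=\kappa\rho(u,v)$ and $A=104\kappa\psi|U|$, where $\kappa=O_\eta(\sqrt{\log s})$.

Suppose a partition of $U$ has cost $\Gamma$, and some of its parts together contain at least $|U|/8$ vertices. The boundaries of these parts in $G$ sum to at most $\partial(U)+2\Gamma$. So one of them has
\begin{equation}\label{eq:avg}
\Phi(S)\le\frac{8\,(\partial(U)+2\Gamma)}{|U|}.
\end{equation}
Here this bound is $O\big(\kappa\psi\,(1+\Gamma/A)\big)$. Part (b) now follows from Lemma~\ref{lem:heat}, since $\Lambda=1+\ln(2s)/\ln T$.

For the first bound in (a), apply Lemma~\ref{lem:gauss} to the partition with a single part, with $m=n$. This gives $\Gamma/A=O_\delta(\sqrt{\log(2n/s)})$.

For the second bound, apply Lemma~\ref{lem:heat} with $T=e^{\sqrt{\ln s}}\ge2$, and then Lemma~\ref{lem:gauss} with $m=8Ts$. This gives
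\begin{equation}\label{eq:quarter}
\frac\Gamma A\le34\sqrt\Lambda+14\beta=O_\delta\Big(\sqrt{1+\frac{\log s}{\log T}}+\sqrt{\log T}\Big)=O_\delta(\log^{1/4}s),
\end{equation}
which completes the proof.
\end{proof}

\paragraph{Algorithmic version.}
All the steps above take polynomial time, so a failure of GS rounding can be turned into a small nonexpanding set.

\begin{corollary}\label{cor:alg}
Let $(k,K)$ be given by (A) or (B), and let $0<\eps<1$. In time $2^{O(k)}\poly(n)$ we can find one of the following.
\begin{enumerate}\itemsep0pt
\item A cut of sparsity at most $(1+\eps)\popt$.
\item A set of size at most $n/r$ and sparsity $O(K/\eps)\,\popt$.
\end{enumerate}
In particular, if $\ploc\ge CK\popt/\eps$ for a large universal constant $C$, we obtain a $(1+\eps)$-approximation to {\sc sparsest cut}.
\end{corollary}

\begin{proof}
Let $X$ come from $2k+3$ rounds of the relaxation. If $\sum_{i>k}\sigma_i\le\frac\eps4\|X\|_F^2$, then Theorems~\ref{thm:col} and~\ref{thm:GS} give a cut of sparsity at most $\psdp/(1-\eps/2)\le(1+\eps)\popt$. Otherwise the set $R$ in \eqref{eq:tail} has sparsity $O(K/\eps)\,\psdp$.
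\end{proof}

\section{Approximating Small-set Expansion}\label{sec:sse}

Theorem~\ref{thm:round} does not use the Lasserre hierarchy. It can equally be applied to a semidefinite program of polynomial size.

\begin{theorem}\label{thm:sse}
Fix $0<\delta\le1$. Given $G$ and $2\le s<n$, in polynomial time we can find a set $S$ with $|S|\le(1+\delta)s$ and
\[
\Phi(S)\le O_\delta\Big(\min\Big\{\sqrt{\log s\,\log(2n/s)},\ \log^{3/4}s\Big\}\Big)\cdot\min_{0<|S^*|\le s}\Phi(S^*).
\]
\end{theorem}

\begin{proof}
Minimize $\sum_{uv}c_{uv}d(u,v)$ over semimetrics $d$ and matrices $B$ such that
\[
\tr B=1,\qquad0\preceq B\preceq s\Diag(B),\qquad d(u,v)\ge B_{uu}+B_{vv}-2B_{uv}.
\]
Here $\Diag(B)$ is the diagonal part of $B$. The upper bound on $B$ is a spectral relative of the spreading constraints in \cite{RST,BFK}.

For $|S^*|\le s$, take $B=\mathbf 1_{S^*}\mathbf 1_{S^*}^T/|S^*|$, and let $d$ be the cut metric of $S^*$ divided by $|S^*|$. This is feasible by Cauchy--Schwarz, and its value is $\Phi(S^*)$. So the program is a relaxation.

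Write an optimal $B$ as $X^TX$. The constraint $B\preceq s\Diag(B)$ says that the Gram matrix of the unit vectors $x_u$, over $X_u\ne0$, has norm at most $s$. This Gram matrix has the same nonzero eigenvalues as $\sum_ux_ux_u^T$. So $X$ is $s$-spread with $\tau=0$, and Theorem~\ref{thm:round}(a) applies.
\end{proof}

Omitting the Lipschitz approximation gives a higher-order Cheeger inequality. For comparison, the loss in \cite{LGT,LRTV} is $\sqrt{\log k}$. The loss in \cite{ABS} is $\sqrt{\log n/\log k}$, for sets that are larger by a power of $k$.

\begin{corollary}\label{cor:cheeger}
If all weighted degrees in $G$ are at most $1$, then for every $2\le k\le n$ some set $S$ has $|S|\le4n/k$ and $\Phi(S)\le O(\log^{1/4}(2n/k))\sqrt{\lambda_k(G)}$.
\end{corollary}

\begin{proof}
Let the rows of $X$ be orthonormal eigenvectors for $\lambda_1,\dots,\lambda_k$, so that $XX^T=I$. Put $a_u=\|X_u\|^2$ and $e_{uv}=\|X_u-X_v\|(\|X_u\|+\|X_v\|)$. By Cauchy--Schwarz, $\sum_{uv}c_{uv}e_{uv}\le k\sqrt{2\lambda_k}$. Both $|a_u-a_v|$ and $\min(a_u,a_v)\|x_u-x_v\|$ are at most $e_{uv}$.

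Average over the sets $\{u:a_u>z\}$ with $z\ge k/2n$, as in Lemma~\ref{lem:unit}. We obtain a nonempty $U$ with $\sum_{u\in U}x_ux_u^T\preceq(2n/k)I$ and
\[
\partial(U)+\sum_{uv\subseteq U}c_{uv}\|x_u-x_v\|\le4\sqrt{2\lambda_k}\,|U| .
\]
Then \eqref{eq:H} holds with $s=2n/k$, $y_u=x_u$, $\eta=1/6$, $\ell_{uv}=\|x_u-x_v\|+\sqrt{\lambda_k}$ and $A=7\sqrt{\lambda_k}\,|U|$. Apply \eqref{eq:quarter} with $\delta=1$, and then \eqref{eq:avg}.
\end{proof}

\section{Small-set Expander Flows}\label{sec:flows}

A demand graph $F$ is \emph{routable} if $G$ supports a multicommodity flow that sends $F_{uv}$ units between each pair $uv$. Such an $F$ satisfies $\mathbf 1_S^TL_F\mathbf 1_S\le\partial(S)$ for every $S$. As observed in \cite{AGS}, a routable $F$ with large $\lambda_k(F)$ therefore confines all sparse cuts of $G$ to the vicinity of a $k$-dimensional subspace.

\begin{theorem}\label{thm:flow}
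Let $(k,K)$ be given by (A) or (B). In polynomial time we can find a routable $F$ and a set $S$ with $|S|\le n/r$ and $\phi(S)\le O(K)\,\lambda_k(F)$. In particular, $\lambda_k(F)=\Omega(\ploc/K)$.
\end{theorem}

\begin{theorem}\label{thm:enum}
Let $0<\eps\le1/2$. Given a routable $F$ with $\lambda_k(F)\ge128\,\popt/\eps$, we can find a cut of sparsity at most $(1+\eps)\popt$ in time $(1/\eps)^{O(k)}\poly(n)$.
\end{theorem}

For constant $\eps$, these two theorems reprove Corollary~\ref{cor:alg} without using Theorems~\ref{thm:GS} and~\ref{thm:col}.

\subsection{Existence of the flow}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $\mathcal B=\{B:0\preceq B\preceq I/k,\ \tr B=1\}$. For $B=X^TX\in\mathcal B$ we have $\tr(L_FB)=\sum_{uv}F_{uv}\|X_u-X_v\|^2$. By LP duality for multicommodity flow,
\[
\max_{F\text{ routable}}\tr(L_FB)=\min_{d\text{ dominates }X}\ \sum_{uv}c_{uv}d(u,v).
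\]
Let $\nu$ be the minimum of this quantity over $B\in\mathcal B$. Both $\mathcal B$ and the set of routable $F$ are convex and compact. So the minimax theorem and Ky Fan's principle give
\[
\nu=\max_{F\text{ routable}}\ \min_{B\in\mathcal B}\ \tr(L_FB)=\max_{F\text{ routable}}\ \frac1k\sum_{i\le k}\lambda_i(F).
\]
Both descriptions of $\nu$ are convex programs of polynomial size. An optimal $F$ has $\lambda_k(F)\ge\nu$. Corollary~\ref{cor:flat} turns an optimal pair $(X,d)$ into a set of size at most $n/r$ and sparsity $O(K)\,\nu$.
\end{proof}

\subsection{Finding the sparsest cut from the flow}

As in \cite{AGS}, we combine subspace enumeration~\cite{ABS} with the cut improvement method of Andersen and Lang~\cite{AL}.

\begin{proof}[Proof of Theorem~\ref{thm:enum}]
Let $S^*$ be a sparsest cut with $m=|S^*|\le n/2$. We try all values of $m$. Let $H$ be the span of the first $k$ eigenvectors of $L_F$. The squared distance from $\mathbf 1_{S^*}$ to $H$ is at most
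\[
\frac{\partial(S^*)}{\lambda_k(F)}\le\frac{\popt\,m}{\lambda_k(F)}\le\frac{\eps m}{128}.
\]
Enumerate a $\sqrt{\eps m/128}$-net, of size $(1/\eps)^{O(k)}$, of the ball of radius $\sqrt m$ in $H$. Some point $w$ of the net has $\|w-\mathbf 1_{S^*}\|^2\le\eps m/64$. For this point, the set $R=\{u:w_u\ge1/2\}$ satisfies $|R\triangle S^*|\le\eps m/16$.

Write $D(Q)=|Q|(n-|Q|)/n$, so that $\phi(Q)=\partial(Q)/D(Q)$ and $|D(Q)-D(R)|\le|Q\triangle R|$. For each candidate $R$, minimize
\[
\frac{\partial(Q)}{D(R)-|Q\triangle R|}
\]
over the sets $Q$ for which the denominator is positive. This can be done by binary search. Indeed, a value below $\alpha$ is attainable exactly when $\min_Q\big(\partial(Q)+\alpha|Q\triangle R|\big)<\alpha D(R)$, and that is a minimum cut problem.

The ratio is always at least $\phi(Q)$. For the set $R$ above and $Q=S^*$, its denominator is at least $D(S^*)-\eps m/8\ge(1-\eps/4)D(S^*)$, because $D(S^*)\ge m/2$. So the best cut found has sparsity at most $\popt/(1-\eps/4)\le(1+\eps)\popt$.
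\end{proof}

\section{Conclusions}

The local expansion gap needed for a $(1+\eps)$-approximation in time $2^{O(r)}\poly(n)$ is at most $O(\eps^{-1}\log^{3/4}n)$, whatever the value of $r$. We have not shown that the exponent $3/4$ is optimal. Of our two losses, the $\sqrt{\log n}$ from Lemma~\ref{lem:lip} cannot be reduced for all $r$ without improving on ARV. One might hope that high dimension helps with this step when $r$ is large. However, Steurer's conjecture in that direction was recently refuted by Ebrahimnejad and Oveis Gharan~\cite{EO}. The other loss is already visible in a purely spectral question.

\medskip\noindent{\bf Question:} \emph{Can the factor $\log^{1/4}(2n/k)$ in Corollary~\ref{cor:cheeger} be replaced by $(\log n)^{o(1)}$?}
\medskip

The hardest case for our argument is $\log k\approx\sqrt{\log n}$, where the heat kernel and Gaussian rounding do equally well. A matching improvement of \eqref{eq:quarter} would bring both the local expansion gap and the ratio for {\sc small-set expansion} down to $(\log n)^{1/2+o(1)}$.

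\end{document}
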